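\documentclass[11pt]{amsart}
\usepackage{palatino,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\PP{{\mathbf P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cX{\mathcal{X}}
\def\K{\mathcal{K}}
\def\mm{\overline{\mathcal{M}}}
\def\sg{\overline{\mathcal{S}}}
\def\fD{\mathfrak{D}}
\def\Br{\mathrm{Br}}
\def\av{\mathrm{av}}
\def\ord{\mathrm{ord}}

\begin{document}
\title[Subvarieties of the moduli space of odd spin curves]{Subvarieties of small codimension in the moduli space of odd spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The pairs $[C,\eta]$ consisting of a smooth complex curve of genus $g$ and an odd theta-characteristic form a finite cover $\pi:\cS_g^-\to\cM_g$, with a modular compactification $\sg_g^-$ due to Cornalba \cite{C1}. Farkas and Verra \cite{FV1} determined its Kodaira dimension in every genus: it is uniruled for $g\leq 11$ and of general type for $g\geq 12$. They also proved unirationality for $g\leq 8$, and recently for $g=9$ \cite{FV2}.

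That a variety is of general type controls only its subvarieties through a very general point. It says nothing about a given hypersurface, and it is not known to rule out a Zariski dense collection of uniruled ones. We extend the general type theorem of \cite{FV1} from $\cS_g^-$ to \emph{all} its subvarieties, in a range of codimensions growing linearly with $g$.

\begin{theorem}\label{all}
Every irreducible subvariety $Y\subset\cS_g^-$ of codimension $c\geq 1$ is of general type, provided that $g\geq 10c+22$.
\end{theorem}

Nothing is assumed about the singularities of $Y$ or about the curves it parameterizes. The linear order of the bound is optimal, because the components of the hyperelliptic locus are unirational and have codimension $g-2$. One cannot allow $Y$ to lie in the boundary, since the divisors of curves with an elliptic tail are uniruled.

Away from two explicit divisors the range is much larger. Let $\cZ_g\subset\cS_g^-$ be the divisor of theta-characteristics having a section with a multiple zero. Let $\fD_g\subset\cM_g$ be a Brill--Noether divisor when $g+1$ is composite, and the Gieseker--Petri divisor of \cite{EH} when $g+1$ is prime.

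\begin{theorem}\label{outside}
Let $Y\subset\cS_g^-$ be an irreducible subvariety of codimension $c\geq1$, not contained in $\cZ_g\cup\pi^{-1}(\fD_g)$. If $g\geq 3c+14$, then $Y$ is of general type. The same holds for $g=3c+13$, if $g+1$ is composite or $g=16$.
\end{theorem}

Thus all but finitely many irreducible hypersurfaces in $\cS_g^-$ are of general type for $g\geq16$, and all of them are for $g\geq 32$. Lang's conjecture predicts that the subvarieties not of general type lie in a proper closed subset, and Theorem \ref{outside} proves this for those of codimension at most $(g-14)/3$. The method also applies to $\cM_g$, where it extends the theorem of Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}.

\begin{theorem}\label{mg}
Every irreducible subvariety of $\cM_g$ of codimension $c\geq1$ is of general type, provided that $g\geq 18c+35$.
\end{theorem}

For instance, the locus of $k$-gonal curves is of general type whenever $(17g+71)/36\leq k\leq (g+1)/2$. We do not claim that the constants in these theorems are optimal, and for $g\leq 15$ we add nothing to \cite{FV1}, \cite{FV2}.

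We outline the proofs. The logarithmic cotangent bundle of the moduli stack is the bundle of quadratic differentials. As the dualizing sheaf of the universal curve is nef, a subsheaf of rank $c$ of this bundle has first Chern class at most $\frac{c}{g-1}\kappa$. Applied to the conormal sheaf of $Y$, this shows that on a smooth model $\widetilde Y$ the class
$$K_{\widetilde Y}-\Bigl(13\lambda-2\alpha_0-3\beta_0-\frac{c}{g-1}\,\kappa\Bigr)$$
is pseudo-effective, up to corrections supported over reducible curves. The delicate point is the presence of automorphisms. We need a Reid--Tai inequality strong enough to survive the loss of $c$ eigenvalues, with $c$ as large as about $g/3$. Theorem \ref{outside} then follows from the combination of $\cZ_g$ and $\fD_g$ used in \cite{FV1}. For $g+1$ composite, the outcome is that
$$K_{\widetilde Y}-\frac{g-12-3c}{3(g-1)}\,\kappa$$
is pseudo-effective. For Theorem \ref{all} both divisors have to be replaced, as they may contain $Y$. In place of $\cZ_g$ we bound the determinant of the cohomology of $\eta$ directly. In place of $\fD_g$ we glue $c$ or $c+1$ general pairs of points on the curves in $Y$, and show that the resulting nodal curves have maximal gonality.

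The model for results of this kind is the work of Weissauer \cite{W} and Tsuyumine \cite{Ts}, following Freitag, on hypersurfaces in Siegel modular varieties. Reid--Tai sums with eigenvalues omitted appear there. See also \cite{Ma} for orthogonal modular varieties, \cite{Ca} for quotients of bounded symmetric domains, and \cite{CCM} for strata of differentials. The Reid--Tai analysis in the case $c=0$ is due to Harris and Mumford \cite{HM} and, for spin curves, to Ludwig \cite{L}. Bounding subsheaves of direct images by nef classes is a technique of Xiao \cite{X}. The gluing of general pairs is borrowed from Aprodu's work on syzygies \cite{A}, which builds on an idea of Voisin.

The paper is arranged as follows. Section 1 fixes the notation and recalls the divisor classes we need. Section 2 contains the estimate for automorphisms, and Section 3 the resulting adjunction inequality. In Section 4 we prove a slope inequality and Theorem \ref{outside}. Theorems \ref{all} and \ref{mg} are proved in Section 5.

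\section{Divisor classes along a subvariety}

\subsection{Three divisor classes.}
All classes are taken on the moduli stacks, with rational coefficients, and we omit pull-backs from the notation. A node has \emph{type} $0$ if it is non-separating, and type $i$ if it separates the curve into parts of genera $i\leq g-i$. Put $\delta=\sum_{i\geq0}\delta_i$. The class $\kappa=12\lambda-\delta$ is ample, and the relative dualizing sheaf of a family of stable curves is nef \cite[Chapter XIV]{ACG}. We set
$$H:=\frac{\kappa}{2g-2}.$$
On $\sg_g^-$ one has $\delta_0=\alpha_0+2\beta_0$ and $\delta_i=\alpha_i+\beta_i$ for $i\geq1$. Here $\beta_0$ is the ramification class of $\pi$. It corresponds to the non-separating nodes which are blown up in the spin curve.

The class computed in \cite[Theorem 0.5]{FV1} can be written as
\begin{equation}\label{Z}
\overline{\cZ}_g\equiv (g-4)\lambda+\kappa-\frac{g-2}{4}\alpha_0-\sum_{i\geq1}\bigl((2g-2i-1)\alpha_i+(2i-1)\beta_i\bigr).
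\end{equation}
By \cite{HM} and \cite[Theorems 1 and 2]{EH}, a positive rational multiple $\overline{\fD}_g$ of the closure of $\fD_g$ has class
\begin{equation}\label{D}
\overline{\fD}_g\equiv(12-b_1)\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i=\kappa-b_1\lambda-\sum_{i\geq1}(b_i-1)\delta_i,
\end{equation}
where
$$b_i=\frac{6i(g-i)}{g+1}\quad\text{or}\quad b_i\geq b_1=\frac{2(g-1)(3g+2)}{g(g+2)},$$
in the Brill--Noether and the Gieseker--Petri case respectively. Note that $b_1\geq5$ for $g\geq13$. Finally, by Moriwaki \cite{Mo}, the class
\begin{equation}\label{Mor}
(8g+4)\lambda-g\delta_0-\sum_{i\geq1}4i(g-i)\delta_i
\end{equation}
is weakly positive over $\cM_g$. In particular it is pseudo-effective on every subvariety of $\mm_g$ meeting $\cM_g$.

\subsection{Limits along a prime divisor.}
From now on $g\geq13$, and $Y$ is an irreducible subvariety of $\cS_g^-$ or of $\cM_g$, of codimension $c<g-2$. The general curve in $Y$ then has no automorphisms. Let $\widetilde Y$ be a smooth projective model of $Y$ with a morphism to $\sg_g^-$, respectively $\mm_g$. We write $L\succeq L'$ if $L-L'$ is pseudo-effective on $\widetilde Y$. The boundary classes are effective on $\widetilde Y$ and $H$ is big. Our aim is therefore to prove that $K_{\widetilde Y}\succeq xH$ for some $x>0$.

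Let $E\subset\widetilde Y$ be a prime divisor, and let $(t,z)$ be coordinates at a general point of $E=\{t=0\}$. We normalize orders of vanishing by $\ord_E(t)=1$. After a base change $t=\tau^N$, the family of curves extends to a stable family. The substitution $\tau\mapsto e^{2\pi i/N}\tau$ acts on this family and induces an automorphism $\gamma$ of the central fibre $C$. We call $E$ \emph{special} if $C$ is singular or $\gamma\neq\mathrm{id}$. There are finitely many special divisors.

An eigenvector $v$ has \emph{exponent} $\theta\in[0,1)$ if $\gamma^*v=e^{2\pi i\theta}v$. A holomorphic function of $\tau$ and of invariant variables which has exponent $\theta$ vanishes to order at least $\theta$.

Let $o$ be a $\gamma$-orbit of $k$ nodes of $C$. We denote by $\theta_o$ the exponent of $\gamma^k$ on the smoothing parameter of one of them, that is, on the tensor product of the cotangent lines of its branches. If the family has local equation $xy=\tau^a$ at these nodes, then $ka/N\equiv\theta_o$ modulo $\mathbb Z$. Hence
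\begin{equation}\label{nodes}
\ord_E(\delta_i)\geq\sum_{o\text{ of type }i}\theta_o.
\end{equation}

A component of $C$ is \emph{inactive} if $\gamma$ restricts to the identity on it, and \emph{active} otherwise. Let $s$ be the degree of $\omega_C$ on the union of the active components. We say that $(C,\gamma)$ is of \emph{bridge type} if this union is a connected curve of arithmetic genus one which meets the rest of $C$ in exactly two nodes, both non-separating and with $\theta_o\geq\frac14$. Let $\Br$ be the sum of the prime divisors $E$ of bridge type.

\subsection{Averaging over fibre powers.}
Choose a generically finite surjection $\mu:B\to\widetilde Y$, with $B$ smooth and projective, such that the moduli map lifts to the stack. We regard classes on $B$ as classes on $\widetilde Y$ by applying $\mu_*/\deg\mu$. Let $f:\cX\to B$ be the family of stable curves and $f_m:\cX^m\to B$ its $m$-th fibre power, a normal variety. Denote by $\omega_j$ the pull-back of $\omega_f$ from the $j$-th factor and by $\Delta_{jk}$ the diagonals. For a Weil divisor $G$ on $\cX^m$ we put
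$$\av(G):=(2g-2)^{-m}\,(f_m)_*(G\cdot\omega_1\cdots\omega_m).$$
The projection formula gives
\begin{equation}\label{av}
\av(f_m^*L)=L,\qquad \av(\omega_j)=H,\qquad \av(\Delta_{jk})=\frac{H}{2g-2}.
\end{equation}

\begin{lemma}\label{average}
Let $G$ be an effective $\mathbb Q$-divisor on $\cX^m$. Suppose that, for each special $E$ and all components $D_1,\dots,D_m$ of $C$, it vanishes to order at least $v_E(D_1,\dots,D_m)$ along the divisor over $E$ swept out by $D_1\times\cdots\times D_m$. Let $\overline v_E$ be the mean of $v_E$ when the factors are chosen independently, a component $D$ having probability $\deg(\omega_{C}|_D)/(2g-2)$. Then $\av(G)\succeq\sum_E\overline v_E\,E$.
\end{lemma}
\begin{proof}
Since the $\omega_j$ are nef, the average of every component of $G$ is pseudo-effective. The degree of $\omega_1\cdots\omega_m$ on $D_1\times\cdots\times D_m$ is $\prod_j\deg(\omega_C|_{D_j})$, so the components over $E$ contribute at least $\overline v_EE$.
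\end{proof}

\section{Automorphisms of stable curves}

For $x\in\mathbb R$ put $\|x\|:=\min\{x-\lfloor x\rfloor,\frac12\}$. If $\gamma$ acts on a vector space $V$ with exponents $\theta_j$, we define
$$\nu(V):=\sum_j\|\theta_j\|.$$
This quantity is additive in exact sequences. If $V$ is a sum of $k\geq2$ lines permuted cyclically, the exponents have the form $(\theta+j)/k$ with $0\leq j<k$. In that case
\begin{equation}\label{perm}
\nu(V)\geq\nu_k:=\sum_{j=0}^{k-1}\Bigl\|\frac jk\Bigr\|\geq\frac k4.
\end{equation}
We have $\nu_2=\frac12$, $\nu_3=\frac56$, and $\nu_k\geq\frac54$ for $k\geq4$.

\begin{lemma}\label{smooth}
Let $\gamma$ be an automorphism of order $n\geq2$, with $\phi$ fixed points, of a smooth curve $D$ of genus $h\geq2$. Put $\nu_D=\nu(H^0(K_D^{\otimes2}))$.
\begin{enumerate}
\item If $n=2$, then $\nu_D\geq\frac{h-2}2$.
\item If $h=2$ and $n\geq3$, then $n\leq10$ and $\nu_D\geq\frac56$. If moreover $n>6$, then $\nu_D\geq\frac{11}{10}$.
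\item If $h\geq3$ and $n\geq3$, then $\nu_D\geq\frac{h+5}{6}+\phi\cdot\max\{0,\frac1{12}-\frac1n\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_0$ be the genus of $D/\gamma$ and $n_1,\dots,n_q$ the branching orders. Put
$$\chi:=\frac{2h-2}{n}=2h_0-2+\sum_i\Bigl(1-\frac1{n_i}\Bigr).$$
Let $m_j$ be the multiplicity of the exponent $j/n$. Riemann--Roch for the eigensheaves of the direct image of $K_D^{\otimes2}$ gives
$$m_j=2\chi+1-h_0-\sum_i\frac{k_{ij}}{n_i}\leq2\chi+1,\qquad m_0=3h_0-3+q.$$
Here $k_{ij}\geq0$ is the least vanishing order, over the $i$-th branch point, of a local quadratic differential of exponent $j/n$. For $n=2$ we get $m_0\leq2h-1$, which proves (1).

For (2), write $D$ as $y^2=F(x)$, with $\gamma$ multiplying $x$ by a root of unity $\zeta\neq1$ and with $F$ a square-free eigenvector of degree $5$ or $6$. Then $\zeta$ has order $2,3,4,5$ or $6$. Correspondingly $n$ equals $4$; $3$ or $6$; $8$; $5$ or $10$; $6$. The exponents on the basis $x^kdx^2/y^2$, $0\leq k\leq2$, are respectively
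$$(0,\tfrac12,\tfrac12),\quad(0,\tfrac13,\tfrac23),\quad(\tfrac14,\tfrac12,\tfrac34),\quad\text{three of }\tfrac15,\tfrac25,\tfrac35,\tfrac45,\quad(\tfrac13,\tfrac12,\tfrac23).$$

We turn to (3). If $n=3$, then $m_0=h-1$, so $\nu_D\geq(2h-2)/3$. If $n=4$, then all $k_{i2}$ vanish, so $m_2\geq m_0$ and $\nu_D\geq(3h-3)/4$. Both bounds suffice, so we assume $n\geq5$.

When $h\geq4$ and $\chi\geq\frac12$, it is enough to prove that
\begin{equation}\label{half}
\nu_D\geq\frac{h-1}2=\frac{h+5}6+\frac{h-4}3.
\end{equation}
Indeed, if $n\geq13$ then $h\geq5$, and $\phi\leq2+\frac{2h}{n-1}\leq4(h-4)$.

Suppose first that $\chi\geq1$, so that $h\geq4$. At least $3h-3-j(2\chi+1)$ exponents are $\geq j/n$, hence
$$n\,\nu_D\geq\sum_{1\leq j\leq n/2}\bigl(3h-3-j(2\chi+1)\bigr).$$
For $n=5$ the sum equals $\frac{18}5(h-1)-3$. For $n\geq6$ it is at least $(3h-3)(n-2)/4$, because $2\chi+1\leq3\chi$. In both cases (\ref{half}) follows.

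Now let $\chi<1$. A cyclic cover cannot have exactly one branch point, so $h_0=0$ and $q\leq5$. Moreover $n$ is the least common multiple of any $q-1$ of the $n_i$. For $q=5$ this leaves only the orders $(2,2,2,3,3)$, which give $2h-2=5$. Thus $q\leq4$, $m_0\leq1$, and all $m_j\leq2$.

If $h=3$ and $m_0=1$, every faithful character occurs $q-2=2$ times in $H^1(D,\mathbb C)$. This forces $n=6$, and $\nu_D\geq(1+1+2+2+3)/6=\frac32$, which suffices. In all other cases the number $p$ of non-zero exponents is at least $\max\{2h,3h-4\}$.

If $\chi\geq\frac12$, then $n\leq4h-4$. The non-zero exponents are at least $\frac1n,\frac1n,\frac2n,\frac2n,\dots$, so $\nu_D\geq p(p+2)/(16(h-1))$. This is at least $\frac32$ for $h=3$, and it gives (\ref{half}) for $h\geq4$.

If $\chi<\frac12$, then all $m_j\leq1$ and $\phi\leq2$. Wiman's bound $n\leq4h+2$ yields
$$\nu_D\geq\frac{1+2+\cdots+2h}{4h+2}=\frac h2\geq\frac{h+5}6+\frac{\phi}{12}.\qedhere$$
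\end{proof}

We give the nodes of type $i$ a \emph{weight} $a_i$, with $a_0=\frac12$, in one of two ways:
\begin{itemize}
\item[(A)] $3c\leq g-7$, and $a_i=5$ for all $i\geq1$.
\item[(B)] $10c\leq g-1$, with $a_i=5$ for $1\leq i\leq5$ and $a_i=1$ for $i\geq6$.
\end{itemize}
We write $a_o$ for the weight of the nodes in an orbit $o$.

\begin{proposition}\label{RT}
Assume (A) or (B). Let $\gamma\neq\mathrm{id}$ be an automorphism of a stable curve $C$ of genus $g$. Put $\epsilon=1$ if $(C,\gamma)$ is of bridge type and $\epsilon=0$ otherwise. Then
$$w:=\nu\bigl(H^0(\omega_C^{\otimes2})\bigr)+\sum_oa_o\theta_o\ \geq\ 1+\frac{cs}{4(g-1)}-\frac\epsilon6.$$
\end{proposition}
\begin{proof}
In both cases $3c\leq g-7$. It is therefore enough to prove that $w-\frac s{12}\geq1-\frac\epsilon6$. If all components are active, then $s=2g-2$, and already $w\geq\frac s{12}$ is enough.

\smallskip
\noindent\emph{Step 1: a reduction.} As in \cite{HM}, we smooth equivariantly all orbits of nodes with $\theta_o=0$. None of them joins an active to an inactive component, so $w$, $s$ and $\epsilon$ are unchanged. We may thus assume that all $\theta_o$ are non-zero.

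Let $D$ denote a component of the normalization of $C$, of genus $h$. Let $P\subset D$ be the set of branches of nodes, and put $Q_D=H^0(K_D^{\otimes2}(P))$. A point of $P$ is \emph{free} if every power of $\gamma$ fixing it is the identity on $D$. A node with two free branches has $\theta_o=0$, so there is none. In particular, a free point moved by $\gamma$ is a branch of a node moved by $\gamma$.

The quotient of $H^0(\omega_C^{\otimes2})$ by $\bigoplus_DQ_D$ is the permutation representation on the nodes. For $D$ active, let $\sigma(D)$ be $\nu(Q_D)$ if $\gamma(D)=D$, and $\frac14\dim Q_D$ otherwise. Define the \emph{excess}
$$e(D):=\sigma(D)+\tfrac18\,\#\{\text{branches on $D$ of moved nodes}\}-\tfrac1{12}(2h-2+|P|).$$
By (\ref{perm}),
\begin{equation}\label{sum}
w-\frac s{12}\geq\sum_{D\text{ active}}e(D)+\sum_oa_o\theta_o.
\end{equation}

\smallskip
\noindent\emph{Step 2: the excess of a component.} If $\gamma(D)\neq D$, then $e(D)$ equals $(7h-7+2|P|)/12$ plus the term for moved nodes. The first summand is negative only for $(h,|P|)=(0,3)$. In that case one of the three nodes is moved, since $g>2$. Hence $e(D)\geq0$.

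Now let $\gamma$ act on $D$ with order $n\geq2$. For an orbit $O\subset P$ put
$$x(O)=\nu\Bigl(\bigoplus_{p\in O}T_p^*D\Bigr)-\frac{|O|}{12}.$$
Then $x(O)\geq\frac13$ if $|O|\geq2$, and $x(O)=\|\theta\|-\frac1{12}$ for a fixed point whose cotangent line has exponent $\theta$. Taking polar parts along $P$ gives
\begin{align}
e(D)&\geq\nu_D-\tfrac{h-1}6+\textstyle\sum_Ox(O)&&\text{if }h\geq2,\label{e2}\\
e(D)&\geq\|2\theta\|-\|\theta\|+\textstyle\sum_Ox(O)&&\text{if }h=1,\label{e1}
\end{align}
where in (\ref{e1}) $\theta$ is the exponent on $H^0(K_D)$. The term for moved nodes can be added to both right-hand sides.

If $h=0$, all but at most two points of $P$ are free and moved, so $e(D)\geq0$.

If $h=1$ and $P$ contains no fixed point, then $e(D)\geq0$. Indeed, $\|2\theta\|-\|\theta\|\geq-\frac16$ unless $\theta=\frac12$, and for $\theta=\frac12$ each orbit is free and contributes $\frac13+\frac14$.

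If $h=1$ and $P$ contains a fixed point $p$, then
\begin{equation}\label{e1p}
e(D)\geq\|2\theta\|-\tfrac1{12}+\textstyle\sum_{O\neq\{p\}}x(O).
\end{equation}
Each term of the last sum is at least $\frac16$, since for $n=6$ there is no second fixed point, and it is at least $\frac13$ for $n=2$. Also $\|2\theta\|\geq\frac13$ for $n\geq3$. So $e(D)\geq0$, unless $D$ is an elliptic tail with $n=2$, in which case $e(D)=-\frac1{12}$.

If $h\geq2$, we call $D$ \emph{large} when $h,n\geq3$. If $D$ is not large, then $e(D)\geq0$ by (\ref{e2}) and Lemma \ref{smooth}, using $P\neq\emptyset$ when $h=2$. If $D$ is large, we obtain $e(D)\geq1+\frac j{12}$, where $j$ is the number of fixed points in $P$ with exponent greater than $\frac12$.

Consider an elliptic tail with $n=2$, and let $\theta'$ be the exponent on the other branch of its node $o$. Then $\theta_o\equiv\frac12+\theta'$ is non-zero. If $\theta'<\frac12$, or if $\gamma$ has order at most $10$ on the neighbouring component, then $a_o\theta_o\geq\frac5{20}$, which compensates the deficit $\frac1{12}$. Otherwise the neighbour is large and $\theta'>\frac12$, and the deficit is compensated by the term $\frac j{12}$.

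It follows that (\ref{sum}) is always non-negative, and at least $1$ if there is a large component. We may therefore assume that some component is inactive and that none is large. Then $\gamma$ has order at most $10$ on every component it preserves. Moreover, once each tail is grouped with its node, all terms of (\ref{sum}) are non-negative.

\smallskip
\noindent\emph{Step 3: border components.} A \emph{border node} joins an inactive component to an active one, which we call a \emph{border component}. Let $D$ be a border component. It is preserved by $\gamma$. Put $e^+(D)=e(D)+\frac12\sum\theta_o$, the sum being over the border nodes on $D$. We claim:
\begin{itemize}
\item[(a)] $e(D)+5\theta_o\geq1$ for every border node $o$ on $D$.
\item[(b)] If $D$ is not an elliptic tail, then $e^+(D)\geq\frac12$, except when $(h,n,|P|)=(0,2,3)$. In that case $e^+(D)\geq\frac5{12}$.
\item[(c)] If $D$ has at least two border nodes, then $e^+(D)\geq1$, except when $h=1$, $|P|=2$ and $\theta\in\{\frac14,\frac12\}$. In that case $e^+(D)\geq\frac56$.
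\end{itemize}

For $h\geq2$ and $n=2$, we have $\nu_D-\frac{h-1}6\geq-\frac16$. Each border node has $\theta_o=\frac12$ and contributes $\frac5{12}$ to (\ref{e2}). All three claims follow.

For $h=2$ and $n\geq3$, we have $e(D)\geq\frac23$ and $\theta_o\geq\frac1{10}$, which gives (a) and (b). With two border nodes, $e^+(D)\geq\nu_D-\frac13+\frac3n\geq1$.

For $h=1$, claims (a) and (b) follow from (\ref{e1p}) and the bounds stated after it, as $\theta_o=\theta\geq\frac1n$. With two border nodes we have $n\leq4$ and
$$e^+(D)\geq\|2\theta\|+\|\theta\|+\theta-\tfrac16.$$
The right-hand side is $\frac56$ for $\theta=\frac14,\frac12$, and at least $1$ otherwise. Any further orbit in $P$ adds at least $\frac16$.

For $h=0$, choose a coordinate $y$ in which $\gamma$ is a rotation, the point $y=0$ is a branch of a border node, and $P$ contains the $n$-th roots of unity. Then $Q_D$ contains $y^{j-2}dy^2/(y^n-1)$ for $1\leq j\leq n-2$, and also for $j=n-1$ if $\infty\in P$. Hence
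$$e(D)\geq\nu_n+\tfrac n{24}-\tfrac5{12},\qquad\text{and}\qquad e(D)\geq\nu_n+\tfrac n{24}\ \text{ if }\infty\in P.$$
Every further free orbit adds at least $\frac n{24}$. The first bound equals $\frac16$ for $n=2$ and $\frac{13}{24}$ for $n=3$, and it is at least $1$ for $n\geq4$. Since $\theta_o\geq\frac1n$, the claims follow.

\smallskip
\noindent\emph{Step 4: conclusion.} If some border component is an elliptic tail, we are done by (a). Assume that none is.

Suppose that there is only one border node. It is then separating, and the active components form one of its sides. If its weight is $5$, we apply (a). Otherwise we are in case (B) and $s\geq11$. Then (b) gives directly
$$w\geq\frac{s+5}{12}\geq1+\frac s{40}\geq1+\frac{cs}{4(g-1)}.$$

Suppose next that there is one border component $D$, with at least two border nodes. We apply (c). In the exceptional case $D$ is the only active component. If its two nodes are separating, their weights are at least $1$, which adds $\theta\geq\frac14$ to our estimate. If they are not, then $\epsilon=1$.

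Suppose finally that there are at least two border components. By (b), we only have to find an extra $\frac1{12}$ for a component $D$ with $(h,n,|P|)=(0,2,3)$. Its two free points belong to an orbit $o$ of two nodes. The other branches of these nodes are not free, so $o$ arises in this way from $D$ alone. If $\theta_o\geq\frac16$, we use the term $a_o\theta_o$. Otherwise $\gamma^2$ has order greater than $6$ on a component $D'$ carrying one of the other branches. If $\gamma$ preserved $D'$, it would have even order at most $10$ there. Therefore $\gamma(D')\neq D'$, and also $\dim Q_{D'}\geq1$. Step 2 gives $e(D')\geq\frac1{12}+\frac18>\frac16$, which suffices for two border components at once.
\end{proof}

\section{An adjunction inequality}

\begin{theorem}\label{adj}
Assume (A) or (B). If $Y\subset\cS_g^-$, then
$$K_{\widetilde Y}\succeq\frac32\kappa-5\lambda-\frac12\alpha_0-2cH-\sum_{i\geq1}\Bigl(a_i-\frac12\Bigr)\delta_i-\frac16\Br.$$
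If $Y\subset\cM_g$, then
$$K_{\widetilde Y}\succeq2\kappa-11\lambda-2cH-\sum_{i\geq1}(a_i-1)\delta_i-\frac16\Br.$$
\end{theorem}
\begin{proof}
The bundle $\mathcal Q=f_*\omega_f^{\otimes2}$ is the pull-back of the logarithmic cotangent bundle of the stack of stable curves, and $c_1(\mathcal Q)=13\lambda-\delta$. The codifferential of the moduli map is a generically surjective rational map $\mathcal Q\dashrightarrow\mu^*\Omega^1_{\widetilde Y}$. Its kernel is a saturated subsheaf $\K\subset\mathcal Q$ of rank $c$. Taking determinants, we obtain
$$K_{\widetilde Y}\equiv13\lambda-\delta-c_1(\K)+\sum_Ek_EE,$$
where $k_E$ is the order along $E$ of the map $\det(\mathcal Q/\K)\dashrightarrow\mu^*K_{\widetilde Y}$. If $E$ is not special, the family of smooth curves extends over its general point, so $k_E\geq0$.

Let $E$ be special. Over the polydisc with coordinates $(\tau,z)$, the sheaf $\K$ is an invariant subbundle of $\mathcal Q$. Choose a frame $q_1,\dots,q_{3g-3}$ of $\mathcal Q$ consisting of eigenvectors, with exponents $\theta_j$, such that $q_1,\dots,q_c$ span $\K$. The $\theta_j$ are the exponents of $\gamma$ on $H^0(\omega_C^{\otimes2})$. The codifferential maps $\mathcal Q$ equivariantly to the logarithmic $1$-forms, which have the invariant frame $dt/t,\,dz_1,dz_2,\dots$. The coefficients of the image of $q_j$ thus have order at least $\theta_j$, and
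\begin{equation}\label{kE}
k_E\geq\sum_{j>c}\theta_j-1.
\end{equation}

We now recover most of the missing exponents. The inclusion $\det\K\to\mathcal Q^{\otimes c}$ defines an effective divisor
$$G\equiv2(\omega_1+\cdots+\omega_c)-c_1(\K)$$
on $\cX^c$, with local equation $\det\bigl(q_j(x_k)\bigr)_{j,k\leq c}$. Near a general point of an inactive component there is an invariant fibre coordinate. Hence $q_j$ vanishes along such a component to order at least $\theta_j$. Expanding the determinant, we see that $G$ vanishes along $D_1\times\cdots\times D_c$ to order at least
$$\sum_{j\leq c}\|\theta_j\|-\frac12\,\#\{k: D_k\text{ is active}\}.$$
The mean number of active factors is $cs/(2g-2)$. By (\ref{av}) we have $\av(G)=2cH-c_1(\K)$. Lemma \ref{average} and (\ref{kE}) now give
\begin{equation}\label{main}
K_{\widetilde Y}\succeq13\lambda-\delta-2cH-\sum_{E\text{ special}}\Bigl(1+\frac{cs}{4(g-1)}-\nu\bigl(H^0(\omega_C^{\otimes2})\bigr)\Bigr)E.
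\end{equation}

Put $R=\alpha_0+\beta_0$ if $Y\subset\cS_g^-$, and $R=\delta_0$ if $Y\subset\cM_g$. In both cases $R-\frac12\delta_0$ is effective. We claim that the coefficient of $E$ in the last sum is at most
$$\ord_E\Bigl(R+\sum_{i\geq1}a_i\delta_i+\frac16\Br\Bigr).$$
For $\gamma\neq\mathrm{id}$ this follows from Proposition \ref{RT} and (\ref{nodes}).

For $\gamma=\mathrm{id}$ the coefficient is $1$ and $C$ is singular. The stable family exists without base change, so every smoothing parameter has positive integral order. The claim is then clear, unless $Y\subset\cS_g^-$ and $C$ has a single node, which is counted by $\beta_0$. In that case the spin cover of the deformation space of $C$ is given, near the limit spin curve, by a square root of the smoothing parameter. Our family lifts to this cover. So the order of the parameter is even, and $\ord_E(\beta_0)\geq1$.

The theorem follows by substituting $\delta=12\lambda-\kappa$ and $\alpha_0+\beta_0=\frac12(\delta_0+\alpha_0)$.
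\end{proof}

\section{Slope inequalities from nodal curves}

\begin{lemma}\label{bridge}
The divisor $\overline{\fD}_g$ has multiplicity at least $b_1-2$ along the locus $W$ of curves consisting of an elliptic curve and a curve of genus $g-2$ meeting in two points.
\end{lemma}
\begin{proof}
Move one point of attachment along the elliptic curve. We obtain curves $\Gamma$ covering $W$, with $\Gamma\cdot\delta_0=-2$ and $\Gamma\cdot\delta_1=1$, on which $\lambda$ and the other $\delta_i$ vanish. The conormal bundle of $W$ restricts on $\Gamma$ to a sum of two line bundles of degree one. Clear denominators and restrict the leading term of the equation of $\overline{\fD}_g$ along $W$ to a general $\Gamma$. If $k$ is the multiplicity, we find $k+\Gamma\cdot\overline{\fD}_g\geq0$, that is, $k\geq b_1-2$.
\end{proof}

\begin{proposition}\label{slope}
Let $\ell\geq0$. Suppose that gluing $\ell$ general pairs of points on a general curve in $Y$ gives a curve outside $\overline{\fD}_{g+\ell}$. Let $b_i$ be the coefficients of (\ref{D}) in genus $g+\ell$, and put $p(x)=\bigl(1-\frac x{2g-2}\bigr)^{2\ell}$. Then
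$$b_1\lambda+\sum_{i\geq1}(b_i-1)\,p(2i-1)\,\delta_i+\frac{b_1-2}4\,p(2)\,\Br\ \preceq\ \Bigl(2g-2+2\ell+\frac{\ell(2\ell-1)}{2g-2}\Bigr)H.$$
\end{proposition}
\begin{proof}
Stabilizing and gluing define a map from $\cX^{2\ell}$ to the stack of stable curves of genus $g+\ell$, outside a subset of codimension two. The Hodge class pulls back to $\lambda$. The class $\kappa$ pulls back to the corresponding class for $2\ell$-pointed curves, which is
$$\kappa+\sum_j\omega_j+\sum_{j<k}\Delta_{jk}.$$
Let $G$ be the pull-back of $\overline{\fD}_{g+\ell}+\sum_{i\geq1}(b_i-1)\delta_i$. It is effective by hypothesis. By (\ref{D}) and (\ref{av}), the right-hand side of the asserted inequality equals $\av(G)+b_1\lambda$.

Let $E$ be special. A node of $C$ of type $i\geq1$ keeps its type after gluing, if no marked point lies on its side of genus $i$. This has probability $p(2i-1)$, and the node then contributes to the order of $G$ at least $b_i-1$ times the order of its smoothing parameter.

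If $E$ is of bridge type, then with probability $p(2)$ no marked point lies on the active subcurve. Let $t_1,t_2$ be the smoothing parameters of its two nodes of attachment. In the deformation space of the glued curve, $t_1=t_2=0$ is a branch of the locus of Lemma \ref{bridge}. Since $\ord_E(t_j)\geq\frac14$, the pull-back of $\overline{\fD}_{g+\ell}$ vanishes to order at least $(b_1-2)/4$. We conclude by Lemma \ref{average}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{outside}]
We are in case (A). Since $Y\not\subset\cZ_g$, formula (\ref{Z}) gives
$$\frac12\alpha_0\preceq\frac{2(g-4)}{g-2}\lambda+\frac2{g-2}\kappa.$$
By Theorem \ref{adj},
$$K_{\widetilde Y}\succeq\frac{3g-10}{2(g-2)}\kappa-2cH-\frac{7g-18}{g-2}\lambda-\frac92\sum_{i\geq1}\delta_i-\frac16\Br.$$
Proposition \ref{slope} with $\ell=0$, together with $b_i\geq b_1\geq5$, gives
$$\lambda+\frac45\sum_{i\geq1}\delta_i+\frac3{20}\Br\preceq\frac\kappa{b_1}.$$
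We multiply this by $\frac{7g-18}{g-2}\geq6$ and obtain $K_{\widetilde Y}\succeq2(c_g-c)H$, where
$$c_g=(g-1)\Bigl(\frac{3g-10}{2(g-2)}-\frac{7g-18}{(g-2)b_1}\Bigr).$$
In the Brill--Noether case $c_g=\frac{g-12}3$. In the Gieseker--Petri case
$$c_g=\frac{2g^2-25g-10}{6g+4}>\frac{g-14}3,$$
and $c_{16}=\frac{51}{50}$. Thus $c_g>c$ under each of our hypotheses.
\end{proof}

\section{Arbitrary subvarieties}

We first find a substitute for the divisor $\cZ_g$.

\begin{proposition}\label{theta}
For every $Y\subset\cS_g^-$ of codimension $c$ one has
$$\alpha_0\preceq4\lambda+(4c+12)H.$$
\end{proposition}
\begin{proof}
Let $r=h^0(C,\eta)$ at a general point of $Y$. By \cite{N}, the Wronskians $\sigma\,d\sigma'-\sigma'd\sigma\in H^0(K_C^{\otimes2})$ of sections of $\eta$ annihilate the tangent space to the locus where $h^0(\eta)\geq r$. They are therefore conormal to $Y$. Take a basis of $H^0(\eta)$ with distinct vanishing orders $v_j$ at some point. The Wronskians have orders $v_j+v_k-1$, for $j<k$, and these take at least $2r-3$ values. Hence $2r\leq c+3$, a bound due to Teixidor i Bigas \cite{Te}.

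On the universal spin curve one has $\eta^{\otimes2}=\omega(-\mathcal E)$, where $\mathcal E$ is the divisor of exceptional components. The classes $\omega\cdot\mathcal E$ and $\mathcal E^2$ push forward to $0$ and $\alpha_0-\delta$ respectively. Let $f'$ be the family of spin curves over $B$. Grothendieck--Riemann--Roch gives Cornalba's relation \cite{C2}
$$c_1(Rf'_*\eta)=\lambda-\frac18(\kappa+\delta-\alpha_0)=\frac{\alpha_0}8-\frac\lambda2.$$

The sheaves $F=f'_*\eta$ and $F'=f'_*(\omega\otimes\eta^{-1})$ have rank $r$, and $F'$ is the dual of $R^1f'_*\eta$. The torsion of $R^1f'_*\eta$ has effective first Chern class, so
$$\frac{\alpha_0}8-\frac\lambda2\preceq c_1(F)+c_1(F').$$
For local frames $\sigma_j$ of $F$ and $\sigma_j'$ of $F'$, the product $\det(\sigma_j(x_k))\cdot\det(\sigma'_j(x_k))$ defines an effective divisor on $\cX^r$, first outside a subset of codimension two and then by closure. Its class is $\sum_k\omega_k-c_1(F)-c_1(F')$. Averaging gives $c_1(F)+c_1(F')\preceq rH$. Therefore $\alpha_0\preceq4\lambda+8rH$.
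\end{proof}

Next we verify the hypothesis of Proposition \ref{slope}. The following dimension count rests on the deformation theory of covers of $\PP^1$, as in \cite{AC}.

\begin{lemma}\label{pencils}
Let $C$ be a general curve in $Y$, and put $\rho=2d-g-2$. Every family of base point free pencils of degree $d$ on $C$ has dimension at most $\max\{\rho,\frac{\rho+c}2\}$.
\end{lemma}
\begin{proof}
We may assume that $Y\subset\cM_g$. The space $\mathcal G$ of curves with a base point free pencil $\varphi$ of degree $d$ is smooth of dimension $3g-3+\rho$. The annihilator of the image of the differential of $\mathcal G\to\cM_g$ at $\varphi$ is
$$H^1(\varphi^*T_{\PP^1})^\vee=H^0\bigl(K_C^{\otimes2}(-R_\varphi)\bigr),$$
where $R_\varphi$ is the ramification divisor.

Suppose that a component of the preimage of $Y$ dominates $Y$, with fibres of dimension $\rho+e$, where $e\geq1$. At a general point $\varphi$ of this component the annihilator has dimension at least $e$. By generic smoothness it lies in the conormal space of $Y$, which has dimension $c$.

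Only finitely many pencils on $C$ have a given ramification divisor. Indeed, this divisor determines the square of $A=\varphi^*\OO(1)$. The Wronski map $G(2,H^0(A))\to|K_C\otimes A^{\otimes2}|$ is finite, being a morphism defined by Pl\"ucker coordinates. It follows that a non-zero quadratic differential vanishes on $R_\varphi$ for only finitely many $\varphi$. Consequently $(\rho+e)+(e-1)\leq c-1$, that is, $\rho+e\leq\frac{\rho+c}2$.
\end{proof}

\begin{proposition}\label{gonality}
Let $\ell\geq c$ and $g+\ell=2k-1$. The curve $C'$ obtained by gluing $\ell$ general pairs of points on a general curve $C$ in $Y$ is not in the closure of the divisor of $k$-gonal curves in $\cM_{2k-1}$.
\end{proposition}
\begin{proof}
Otherwise $C'$ carries a torsion-free sheaf of rank one and degree $k$ with two independent sections. Pull it back to $C$ and remove the torsion and the base points. Each node at which the sheaf is not locally free, or at which both sections vanish, lowers the degree by at least one. The resulting pencil identifies the two branches of every other node. For some $j\geq0$, we have thus found a base point free pencil of degree at most $k-j$ identifying $\ell-j$ of the pairs.

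Since the pairs are general, such pencils move in a family of dimension at least $\ell-j$. On the other hand $\rho\leq\ell-1-2j$, so Lemma \ref{pencils} bounds this dimension by $\ell-j-\frac12$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{all} and \ref{mg}]
In both theorems $g\geq10c+22\geq32$, so we are in case (B). Choose $\ell\in\{c,c+1\}$ with $g+\ell$ odd. Then $10\ell\leq g-1$. We take for $\fD_{g+\ell}$ the Brill--Noether divisor of Proposition \ref{gonality}, so that Proposition \ref{slope} applies.

Bernoulli's inequality gives $p(x)\geq(1-\frac x{20})^2$ for $0\leq x\leq20$. Moreover $b_1\geq5$, and $b_i\geq\frac56\,i\,b_1$ for $2\leq i\leq5$. Hence $(b_i-1)p(2i-1)\geq\frac7{10}b_1$ for $1\leq i\leq5$, and $\frac{b_1-2}4p(2)\geq\frac1{10}b_1$. Dividing the inequality of Proposition \ref{slope} by $b_1=6\frac{g+\ell-1}{g+\ell+1}$, we obtain
\begin{equation}\label{S}
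\lambda+\frac7{10}\sum_{i=1}^5\delta_i+\frac1{10}\Br\preceq\Bigl(\frac{g+\ell+1}3+\frac\ell{50}\Bigr)H.
\end{equation}

Let $Y\subset\cM_g$. Theorem \ref{adj} gives
$$K_{\widetilde Y}\succeq(4g-4-2c)H-11\lambda-4\sum_{i=1}^5\delta_i-\frac16\Br.$$
Using $11$ times (\ref{S}), we get $K_{\widetilde Y}\succeq xH$, where
$$3x=g-23-6c-\frac{583}{50}\,\ell>g-18c-35.$$
This proves Theorem \ref{mg}.

Let $Y\subset\cS_g^-$. Theorem \ref{adj} and Proposition \ref{theta} give
$$K_{\widetilde Y}\succeq(3g-9-4c)H-7\lambda-\frac92\sum_{i=1}^5\delta_i-\frac12\sum_{i\geq6}\delta_i-\frac16\Br.$$
For $6\leq i\leq g/2$ we have $4i(g-i)-g\geq23g-144\geq18(g-1)$. The pseudo-effectivity of Moriwaki's class (\ref{Mor}) therefore implies
\begin{equation}\label{M}
\lambda+\frac92\sum_{i\geq6}\delta_i\preceq\frac g2H.
\end{equation}
Using $\frac{62}9$ times (\ref{S}) and $\frac19$ times (\ref{M}), we get $K_{\widetilde Y}\succeq xH$, where
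$$54x=35g-610-216c-\frac{3286}{25}\,\ell\geq35g-348c-742.$$
For $g\geq10c+22$ the right-hand side is at least $2c+28>0$. Thus $K_{\widetilde Y}$ is big, which proves Theorem \ref{all}.
\end{proof}

\end{document}
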